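\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\term}[1]{{\textit{\textbf{#1}}}}
\newcommand{\HH}{\mathcal H}
\newcommand{\BH}{\mathcal B(\mathcal H)}

\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Quasisimilarity and invariant subspaces]
{Quasisimilarity does not preserve the existence of invariant subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that there are two quasisimilar quasinilpotent operators on the separable Hilbert space such that one has an invariant subspace of infinite dimension and codimension, while the other has no non-trivial invariant subspaces. This answers an old question about quasisimilarity in the negative. We also determine exactly which operators without invariant subspaces are quasisimilar to an operator that has one, and we prove that each of them is quasisimilar to a reflexive operator.
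\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Non-trivial closed invariant subspaces are known to exist for many classes of operators. Among them are the compact operators, by Aronszajn and Smith~\cite{AS}, the subnormal operators, by Brown~\cite{B}, and the contractions with rich spectrum, by Brown, Chevreau and Pearcy~\cite{BCP}. Operators with no such subspaces were constructed on non-reflexive Banach spaces by Enflo~\cite{E} and Read~\cite{Re}. The Hilbert space resisted until 2026. In that year an operator without hyperinvariant subspaces appeared in~\cite{OA}, and an operator without invariant subspaces in~\cite{Cl}. Mathur and Gupta~\cite{MG} carried the second construction over to the reflexive $L^p$ spaces. The classical theory is presented in the book of Radjavi and Rosenthal~\cite{RR}.

A standard way of finding invariant subspaces is to transfer them from a better understood operator, and Sz.-Nagy and Foia\c s~\cite{SF} introduced quasisimilarity for this purpose. The present paper is about the following question.

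\emph{If two operators on a Hilbert space are quasisimilar and one of them has a non-trivial invariant subspace, must the other have one as well?}

The question dates from the early 1970s; see the unsolved problems in~\cite{RR} and the discussion in~\cite[Chapter~4]{K}. Let us fix the terminology. Throughout, $\HH$ is a separable, infinite-dimensional, complex Hilbert space, operators are bounded and subspaces are closed. A \term{quasiaffinity} is an injective operator with dense range. Hilbert space operators $T$ and $T'$ are \term{quasisimilar} if $XT=T'X$ and $YT'=TY$ for some quasiaffinities $X$ and $Y$. An operator is \term{transitive} if it has no non-trivial invariant subspaces. As in~\cite{APTT}, a \term{half-space} is a subspace whose dimension and codimension are both infinite. The commutant of $T$ is denoted by $\{T\}'$.

The main evidence for a positive answer was the corresponding result for subspaces invariant under the whole commutant.

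\begin{theorem}\cite{SF}, \cite{Ho}\label{hoover}
If two operators are quasisimilar and one of them has a non-trivial hyperinvariant subspace, then so does the other.
\end{theorem}

Finer properties can be lost. Quasisimilar operators may have different spectra (see \cite{Ho} and~\cite{H2}), and Herrero~\cite{H1} showed that their lattices of hyperinvariant subspaces need not be isomorphic. Foia\c s, Hamid, Onica and Pearcy (see \cite{FP} and~\cite{FHOP}) used quasisimilarity of the ampliations $T\oplus T\oplus\cdots$ to reduce the hyperinvariant subspace problem to contractions with rich spectrum. An ampliation is never transitive, so this does not decide our question even when a transitive operator is at hand.

Our starting point is the proof of the following theorem of Popov and Tcaciuc. Its spectral hypothesis was later removed by Tcaciuc~\cite{T}.

\begin{theorem}\cite{PT}\label{pt}
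Let $T$ be an operator on a complex Banach space. If some point $\mu$ of the boundary of $\sigma(T)$ is not an eigenvalue, then $T-F$ has an invariant half-space for some operator $F$ of rank at most one.
\end{theorem}

The half-space is spanned by resolvent vectors $(\lambda_n-T)^{-1}e$ with $\lambda_n\to\mu$. After normalization these are approximate eigenvectors, with errors along the single vector $e$, and the absence of eigenvalues yields a basic subsequence. The natural rank one correction turns them into true eigenvectors, so it cannot produce an operator quasisimilar to a transitive one. We use the same vectors, but we change the norm on their span instead of correcting the operator. This inserts an approximate Jordan block by means of a similarity. Infinitely many insertions then lead to a quasisimilar operator with an invariant half-space.

In Section~\ref{main} we carry this out for every quasinilpotent operator whose commutant contains a quasiaffinity divisible by all of its powers. In Section~\ref{transitive} we show that the transitive operator of~\cite{Cl} can be arranged to have this property. Hence the question above has a negative answer, even for quasinilpotent operators (Theorem~\ref{answer}). In Section~\ref{reflexive} we find the exact obstruction. The quasisimilarity class of a transitive operator $T$ consists of transitive operators if and only if every non-zero member of $\{T\}'$ divides a non-zero polynomial in $T$. In all other cases the class contains a reflexive operator (Theorem~\ref{criterion}). Here we say that $A$ \term{divides} $p(T)$ if $p(T)=BA$ for some $B\in\BH$.

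We close the introduction with three elementary observations, which we use freely.

\begin{proposition}\label{facts}
Let $T\in\BH$.
\begin{enumerate}
\item If $T$ is transitive, then every non-zero $A\in\{T\}'$ is a quasiaffinity.
\item If $A\in\{T\}'$ is a quasiaffinity and $p(T)=BA$, then $B\in\{T\}'$ and $p(T)=AB$. In particular, $A^*$ divides $p(T)^*$.
\item If $T$ and $T^*$ have no eigenvalues and $T'$ is quasisimilar to $T$, then every non-trivial invariant subspace of $T'$ is a half-space.
\end{enumerate}
\end{proposition}

The first holds because $\ker A$ and $\overline{\ran A}$ are $T$-invariant. For the second, note that $BT-TB$ and $AB-p(T)$ vanish on the range of $A$. For the third, a non-trivial invariant subspace of finite dimension or codimension gives an eigenvector of $T'$ or of $T'^*$, and $Y$ or $X^*$ maps it to an eigenvector of $T$ or of $T^*$.

\section{Invariant half-spaces}\label{main}

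A quasiaffinity $A$ will be called \term{flat} for $T$ if for every $N\ge0$ there is $A_N\in\{T\}'$ such that $A=A_NT^N$. For example, convolution with $e^{-1/t}$ on $L^2(0,1)$ is flat for the Volterra operator. If $T$ admits a flat quasiaffinity, then $T$ is itself a quasiaffinity, because $A=A_1T=TA_1$.

As in~\cite{APTT} and~\cite{PT}, for $e\in\HH$ and $\lambda\notin\sigma(T)$ we write $h(\lambda,e)=(\lambda-T)^{-1}e$. Then
\begin{equation}\label{Th}
Th(\lambda,e)=\lambda h(\lambda,e)-e.
\end{equation}
The first lemma is the argument of~\cite{PT}, with attention paid to the size of the error.

\begin{lemma}\label{vectors}
Let $T\in\BH$ be injective and quasinilpotent. Then there are non-zero scalars $\lambda_n\to0$ and a weakly null sequence of unit vectors $(x_n)$ such that $\norm{Tx_n-\lambda_nx_n}\le\abs{\lambda_n}^n$ for all $n$.
\end{lemma}

\begin{proof}
Since $T$ is not nilpotent, $0$ is an essential singularity of its resolvent. So there are $\lambda_n$ with $0<\abs{\lambda_n}<1/n$ and $\abs{\lambda_n}^n\norm{(\lambda_n-T)^{-1}}\ge n$. By the uniform boundedness principle, there is a unit vector $e$ such that $\abs{\lambda_n}^n\norm{h(\lambda_n,e)}\ge1$ for infinitely many $n$. We keep only these terms. The inequality survives the renumbering because $\abs{\lambda_n}<1$.

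Put $x_n=h(\lambda_n,e)/\norm{h(\lambda_n,e)}$. The required estimate follows from~\eqref{Th}. In particular $Tx_n\to0$, so every weak cluster point of $(x_n)$ lies in $\ker T=\{0\}$.
\end{proof}

On the span of finitely many of these vectors, $T$ is very close to a diagonal matrix with small distinct entries. Such a matrix is similar to a small perturbation of a Jordan block. The similarity magnifies the error in $x_n$ only by a fixed power of $1/\abs{\lambda_n}$, and Lemma~\ref{vectors} allows for this.

\begin{proposition}\label{insert}
Let $T\in\BH$ be injective and quasinilpotent. Let $B\in\BH$ be such that for every $N$ there is a constant $C_N$ with $\norm{Bx}\le C_N\norm{T^Nx}$ for all $x$. Fix $m\in\mathbb N$, $\eta>0$, $\delta\in(0,1)$ and a finite set $F\subseteq\HH$. Then there are orthonormal vectors $u_0,\dots,u_m$ and an invertible contraction $S\in\BH$ such that
\begin{enumerate}
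\item $\norm{TP}\le\delta$, and $\norm{Pf}\le\delta$ for all $f\in F$;
\item $\norm{S-Q}\le\delta$ and $\norm{BS^{-1}-B}\le\delta$;
\item $\norm{STS^{-1}-QTQ-\eta J}\le\delta$.
\end{enumerate}
Here $P$ is the orthogonal projection onto $\Span\{u_0,\dots,u_m\}$, $Q=I-P$, and $J=\sum_{k=1}^m\ip{\,\cdot\,}{u_k}u_{k-1}$.
\end{proposition}

\begin{proof}
Let $\lambda_n$ and $x_n$ be as in Lemma~\ref{vectors}. We have $\norm{T^{m+1}x_n-\lambda_n^{m+1}x_n}=O(\abs{\lambda_n}^n)$, and so $\norm{Bx_n}=O(\abs{\lambda_n}^{m+1})$. Hence
\begin{equation}\label{fast}
\abs{\lambda_n}^{-m}\bigl(\norm{Tx_n-\lambda_nx_n}+\norm{Bx_n}\bigr)\longrightarrow0.
\end{equation}
Fix $c>0$ with $4(m+1)(1+\norm T)c\le\delta/2$.

Given $\nu\in\mathbb N$, select $m+1$ terms with indices larger than $\nu$, and relabel them $x_0,\dots,x_m$ and $\lambda_0,\dots,\lambda_m$, in such a way that
\[
\abs{\lambda_0}\le\frac\eta4,\qquad
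\abs{\lambda_{j+1}}\le\frac{\abs{\lambda_j}}2,\qquad
\Bigl\|\sum_ja_jx_j\Bigr\|\ge\frac12\max_j\abs{a_j}
\]
for all scalars $a_j$. The last condition can be met because the sequence is weakly null, so that the Gram matrix of the selected vectors can be made close to the identity. Below, $o(1)$ denotes a quantity that tends to $0$ as $\nu\to\infty$, with $m$, $\eta$, $c$ and $F$ fixed.

Let $Z=\Span\{x_0,\dots,x_m\}$, and let $u_0,\dots,u_m$ be any orthonormal basis of $Z$. Every bounded linear map $R$ defined on $\HH$ satisfies
\begin{equation}\label{RP}
\norm{RP}\le2\sum_{j=0}^m\norm{Rx_j}.
\end{equation}
Thus $\norm{TP}$, $\norm{BP}$ and $\norm{Pf}$, for $f\in F$, are all $o(1)$.

Let $S$ be the identity on $Z^\perp$, and define it on $Z$ by
\begin{equation}\label{S}
Sx_j=c\sum_{k=0}^j\eta^{-k}\prod_{i<k}(\lambda_j-\lambda_i)\,u_k .
\end{equation}
Since $\abs{\lambda_j-\lambda_i}\le\eta/2$, we have $\norm{Sx_j}\le2c$. By~\eqref{RP},
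\begin{equation}\label{SP}
\norm{S-Q}=\norm{SP}\le\frac{\delta}{2(1+\norm T)}.
\end{equation}
As $Z$ reduces $S$, it follows that $S$ is a contraction. The system~\eqref{S} is triangular with non-zero diagonal, so $S$ is invertible. Newton's interpolation formula gives the inverse in terms of divided differences:
\[
S^{-1}u_k=\frac{\eta^k}{c}\sum_{j=0}^k\frac{x_j}{\prod_{i\le k,\ i\ne j}(\lambda_j-\lambda_i)} .
\]
For $i\ne j$ we have $\abs{\lambda_j-\lambda_i}\ge\abs{\lambda_j}/2$. Therefore the coefficient of $x_j$ has modulus at most $c^{-1}(2\eta/\abs{\lambda_j})^m$. Define $D$ on $Z$ by $Dx_j=\lambda_jx_j$. From~\eqref{fast} we get
\begin{equation}\label{small}
\norm{BS^{-1}P}=o(1)\qquad\text{and}\qquad\norm{(T-D)S^{-1}P}=o(1).
\end{equation}
In particular, $BS^{-1}-B=BS^{-1}P-BP$ has norm $o(1)$.

Define $\Lambda$ on $Z$ by $\Lambda u_k=\lambda_ku_k$. Comparing the coefficients of $u_k$ in~\eqref{S}, we see that $(\Lambda+\eta J)Sx_j=\lambda_jSx_j$. That is, $SDS^{-1}=\Lambda+\eta J$ on $Z$. Since $\norm\Lambda=o(1)$, it follows from~\eqref{small} that $\norm{STS^{-1}P-\eta J}=o(1)$. On the other hand,
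\[
STS^{-1}Q=STQ=QTQ+SPTQ,
\]
and $\norm{SPTQ}\le\delta/2$ by~\eqref{SP}. All three assertions hold once $\nu$ is large.
\end{proof}

We now come to the main ingredient of the paper. We look for non-zero vectors $v$ and $w$ with $\ip{T'^kv}{w}=0$ for all $k$. Each inserted block is used to cancel finitely many of these numbers. The successive correction of a pair of vectors follows the scheme introduced by Brown~\cite{B}; here the operator changes at each step as well.

\begin{theorem}\label{maintheorem}
Let $T\in\BH$ be a quasinilpotent operator that admits a flat quasiaffinity. Then $T$ is quasisimilar to a quasinilpotent operator $T'\in\BH$ that has an invariant half-space.
\end{theorem}

\begin{proof}
Let $A=A_NT^N$ be flat for $T$. Put $\eta_n=2^{-n-3}$ for $n\ge0$, and let $(d_j)_{j\ge0}$ be dense in $\HH$. For a quasinilpotent operator $R$ and $v,w\in\HH$, define
\[
\rho_n(R,v,w)=\Bigl(\sum_{k\ge0}\eta_n^{-2k}\abs{\ip{R^kv}{w}}^2\Bigr)^{1/2},
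\qquad
M_n(R)=\max_{\abs z=2\eta_n}\norm{(z-R)^{-1}}.
\]
By Parseval's identity, $\rho_n(R,v,w)$ is the norm of the function $\ip{z(z-R)^{-1}v}{w}$ in $L^2$ of the circle $\abs z=\eta_n$ with normalized arc length.

We shall construct invertible contractions $X_n$ and vectors $v_n$, $w_n$. Write
\[
T_n=X_nTX_n^{-1}\qquad\text{and}\qquad Y_n=AX_n^{-1}.
\]
Both $X_n$ and $Y_n^*$ have dense range. So, as soon as $X_n$ is known, we can fix a finite set $F_n$ that contains $d_n$ and the earlier sets $F_i$, and is such that each of $d_0,\dots,d_n$ lies within $\eta_n$ of $X_nF_n$ and within $\eta_n$ of $Y_n^*F_n$. We require the following for all $n$.
\begin{enumerate}
\item[(a)] $\rho_n(T_n,v_n,w_n)<\eta_n^2$.
\item[(b)] $\norm{v_{n+1}-v_n}\le2\eta_n$, $\norm{w_{n+1}-w_n}\le2\eta_n$ and $\norm{Y_{n+1}-Y_n}\le\eta_n$.
\item[(c)] For $f\in F_n$, the vectors $(X_{n+1}-X_n)f$, $(Y_{n+1}-Y_n)^*f$ and $(T_{n+1}-T_n)f$ have norm at most $\eta_n$.
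\item[(d)] $M_l(T_{n+1})\le\max\{M_l(T_n),\eta_l^{-1}\}+\eta_n$ for $0\le l\le n$.
\end{enumerate}

Let $X_0=I$ and let $w_0$ be any unit vector. By dominated convergence, $\rho_0(T,v,w_0)\to0$ as $v$ runs through an orthonormal sequence. So (a) holds at $n=0$ for some unit vector $v_0$.

Suppose that $X_n$, $v_n$ and $w_n$ are given and satisfy (a). Put $\varphi_k=\ip{T_n^kv_n}{w_n}$. Since $T_n$ is quasinilpotent, there is $m$ such that
\begin{equation}\label{tail}
\sum_{k>m}\eta_{n+1}^{-2k}\abs{\varphi_k}^2<\eta_{n+1}^4 .
\end{equation}
We have $Y_n=A_NX_n^{-1}T_n^N$ for every $N$, so Proposition~\ref{insert} applies to $T_n$ with $B=Y_n$. Apply it with this $m$, with $\eta=\eta_n$, $\delta=1/\nu$ and $F=\{d_0,\dots,d_\nu\}$. The resulting objects $u_k$, $S$, $P$, $Q$ and $J$ depend on $\nu$, and we let $\nu\to\infty$. Then $P\to0$, $S\to I$ and $ST_nS^{-1}\to T_n$ strongly, while $Y_nS^{-1}\to Y_n$ in norm.

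For $z\ne0$ consider the block diagonal operator
\[
G(z)=Q(z-T_n)^{-1}Q+(z-\eta_nJ)^{-1}P .
\]
On each circle centred at $0$ it is bounded independently of $\nu$, and
\[
(z-QT_nQ-\eta_nJ)\,G(z)=I+QT_nP(z-T_n)^{-1}Q .
\]
Hence $(z-ST_nS^{-1})G(z)\to I$ in norm. Since $z-ST_nS^{-1}$ is invertible, we conclude that
\begin{equation}\label{resolvent}
\norm{(z-ST_nS^{-1})^{-1}-G(z)}\longrightarrow0
\end{equation}
uniformly on each such circle. Note also that $\norm{G(z)}\le\max\{M_l(T_n),\eta_l^{-1}\}$ when $\abs z=2\eta_l$ and $l\le n$.

Now put
\[
v=Qv_n-\sum_{k=0}^m\eta_n^{-k-1}\varphi_ku_k,
\qquad
w=Qw_n+\eta_nu_0 .
\]
By (a), $\norm{v-v_n}\le\norm{Pv_n}+\eta_n$, and clearly $\norm{w-w_n}\le\norm{Pw_n}+\eta_n$. Expanding $z(z-\eta_nJ)^{-1}$ in powers of $1/z$, we find
\[
\ip{zG(z)v}{w}=\ip{z(z-T_n)^{-1}Qv_n}{Qw_n}-\sum_{k=0}^m\varphi_kz^{-k}.
\]
The right-hand side converges to $\sum_{k>m}\varphi_kz^{-k}$, uniformly for $\abs z=\eta_{n+1}$. By \eqref{tail} and~\eqref{resolvent}, $\rho_{n+1}(ST_nS^{-1},v,w)<\eta_{n+1}^2$ for large $\nu$. So, for large $\nu$, the choice $X_{n+1}=SX_n$, $v_{n+1}=v$, $w_{n+1}=w$ satisfies (b), (c) and (d), and it satisfies (a) at $n+1$. This completes the construction.

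By (d), $\sup_nM_l(T_n)<\infty$ for every $l$. Cauchy's formula gives constants $C_l$ such that
\begin{equation}\label{powers}
\norm{T_n^k}\le C_l(2\eta_l)^k\qquad\text{for all $n$ and $k$.}
\end{equation}
In particular $(T_n)$ is bounded. By (b) and (c), there are operators $T'$, $X$ and $Y$ such that $T_n\to T'$ and $X_n\to X$ strongly, and $Y_n\to Y$ in norm. The bounds~\eqref{powers} pass to $T'$, so $T'$ is quasinilpotent. Taking limits also gives
\[
XT=T'X,\qquad YT'=TY,\qquad YX=A .
\]
The last identity shows that $X$ is injective and that $Y$ has dense range. By (c), each of $d_0,\dots,d_n$ lies within $3\eta_n$ of $XF_n$ and within $3\eta_n$ of $Y^*F_n$. So $X$ and $Y^*$ have dense range too, and $T'$ is quasisimilar to $T$.

Finally, since $\sum_n2\eta_n=1/2$, the sequences $(v_n)$ and $(w_n)$ converge to non-zero vectors $v_\infty$ and $w_\infty$. By (a), $\abs{\ip{T_n^kv_n}{w_n}}\le\eta_n^{k+2}$, and therefore $\ip{T'^kv_\infty}{w_\infty}=0$ for all $k\ge0$. The closed span of the orbit of $v_\infty$ is thus a non-trivial invariant subspace of $T'$. It is a half-space by Proposition~\ref{facts}, because $T$ is a quasinilpotent quasiaffinity.
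\end{proof}

\section{Transitive operators}\label{transitive}

To apply Theorem~\ref{maintheorem} we need a transitive operator with a flat quasiaffinity. Lemma~\ref{step} and the proof of transitivity below are not ours. They come from~\cite{Cl}, and we follow the account in~\cite{MG}, rewritten in terms of tensor products. What we add is the flat quasiaffinity, which is a strong limit of normalized powers. Since it depends on the details of the construction, we give the whole argument.

\begin{lemma}\cite{Cl}, \cite[Section~4]{MG}\label{step}
Let $t$ be a cyclic nilpotent contraction on a Hilbert space $K$ of finite dimension $q\ge3$, and let $0<\tau<1$. Then there are $d\ge1$, $\varepsilon>0$ and a cyclic nilpotent operator $s$ on $K\otimes\mathbb C^{d+1}$ such that
\begin{enumerate}
\item $\norm{s-t}\le\tau$ and $\norm{\varepsilon^{-1}s^q-t(E^+-E^-)}\le2\tau$;
\item if $E^-v\ne0$ and $E^+w\ne0$, then $\ip{s^kv}{w}\ne0$ for some $k\ge2$.
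\end{enumerate}
Here $t$ stands for $t\otimes I$, the standard basis of $\mathbb C^{d+1}$ is $e_0,\dots,e_d$, and $E^-$, $E^+$ are the orthogonal projections onto $K\otimes e_0$ and $K\otimes e_d$, respectively.
\end{lemma}

\begin{proof}
Consider the vectors $(\sum_j\alpha_j^k)_{k=1}^{q-1}$ arising from finite lists of scalars with $\abs{\alpha_j}\le\tau$. They form an additive semigroup. By Newton's identities and the continuity of roots, it contains a neighbourhood of $0$, so it is all of $\mathbb C^{q-1}$. Adding zeros to the list if necessary, we obtain $d\ge2q$ and scalars $\alpha_0=-1,\alpha_1,\dots,\alpha_{d-1},\alpha_d=1$ such that $\abs{\alpha_j}\le\tau$ for $0<j<d$, and $\sum_{j=0}^d\alpha_j^k=0$ for $1\le k<q$. Their elementary symmetric functions of degrees $1,\dots,q-1$ then vanish as well.

Let $Le_j=e_{j+1}$ for $j<d$ and $Le_d=0$, and put
\[
y=t\otimes\diag(\alpha_0,\dots,\alpha_d)+\tau\,I\otimes L .
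\]
Then $y$ commutes with $t$, and $\norm{y-t(E^+-E^-)}\le2\tau$. Regard $y$ as a triangular matrix over the commutative ring $\mathbb C[t]$. Since $t^q=0$, its characteristic polynomial is $\prod_j(\zeta-\alpha_jt)=\zeta^{d+1}$. Hence $y^{d+1}=0$ by the Cayley--Hamilton theorem.

Let $g$ be a cyclic vector for $t$ in $K$, and put $g_{ij}=t^iy^j(g\otimes e_0)$. For $j\le d$, this vector equals $\tau^jt^ig\otimes e_j$ modulo $K\otimes\Span\{e_0,\dots,e_{j-1}\}$. So the vectors $g_{ij}$ with $0\le i<q$ and $0\le j\le d$ form a basis. Define $Rg_{q-1,j}=g_{0,j+1}$, and $Rg_{ij}=0$ for $i<q-1$. Let $s=t+\varepsilon R$, where $\varepsilon=\tau/\norm R$. In the order $g_{00},\dots,g_{q-1,0},g_{01},\dots,g_{q-1,d}$, the operator $s$ maps each basis vector to a non-zero multiple of the next one and annihilates the last. Thus $s$ is cyclic and nilpotent. Also $s^qg_{ij}=\varepsilon g_{i,j+1}$, that is, $s^q=\varepsilon y$. This proves the first assertion.

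The invariant subspaces of $s$ are the spaces $\ran s^l$. From $E^-y=-tE^-$ we get $E^-s^{q^2}=0$. So a vector $v$ with $E^-v\ne0$ generates $\ran s^l$ for some $l<q^2$, and the vectors $s^kv$ with $k\ge2$ span $\ran s^{l+2}$. From $yE^+=tE^+$ and $d\ge2q$ we get
\[
\ran E^+\subseteq\ker s^{q^2}=\ran s^{q(d+1)-q^2}\subseteq\ran s^{l+2}.
\]
This proves the second assertion.
\end{proof}

\begin{proposition}\label{tower}
There is a transitive quasinilpotent operator $T\in\BH$ with $\norm T<1$ that admits a flat quasiaffinity.
\end{proposition}

\begin{proof}
Let $t_0$ be one half of the nilpotent Jordan block on $K_0=\mathbb C^3$. Given $t_n$ on $K_n$, with $q_n=\dim K_n$, apply Lemma~\ref{step} with a number $\tau_n$ to be specified. We obtain $t_{n+1}$ on $K_{n+1}=K_n\otimes\mathbb C^{d_n+1}$, together with $\varepsilon_n$ and $E_n^\pm$. We always take $\tau_0\le1/8$ and $\tau_{n+1}\le\tau_n/2$, so that $\norm{t_n}\le3/4$.

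Embed $K_n$ in $K_{n+1}$ by $v\mapsto v\otimes(e_0+e_{d_n})/\sqrt2$, and let $\HH$ be the completion of the union. Thus $\HH$ is an infinite tensor product. An operator on $K_n$ acts on $\HH$, with the same norm, by tensoring with the identity, and it commutes with $E_l^\pm$ for $l\ge n$. The operators $t_n$ converge in norm to an operator $T$, with $\norm{T-t_n}\le2\tau_n$ and $\norm T\le3/4$.

Let $\mathcal I_n$ be the closed unit ball of $\Span\{t_n^k:k\ge2\}$. For $n\ge1$, the second part of Lemma~\ref{step} and compactness give $\mu_n>0$ with the following property.
\begin{enumerate}
\item[($*$)] If $v,w\in K_n$ have norm at most $2$, and $\norm{E_{n-1}^-v}\ge1/5$ and $\norm{E_{n-1}^+w}\ge1/5$, then $\ip{av}{w}\ge\mu_n$ for some $a\in\mathcal I_n$.
\end{enumerate}
Put $\mu_0=1$ and $\gamma_n=2^{-n-3}\min\{\mu_0,\dots,\mu_n\}$. Define also
\[
k_0=2,\quad c_0=4,\qquad k_{n+1}=k_n-2+2q_n,\quad c_{n+1}=c_n\varepsilon_n^{-2}.
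\]
The numbers $\gamma_n$, $k_n$ and $c_n$ are known before $\tau_n$ is chosen. We claim that the following hold when $\tau_n$ is small enough.
\begin{enumerate}
\item[(a)] $\dist(a^+E_n^++a^-E_n^-,\mathcal I_{n+1})\le\gamma_n$ for all $a^+,a^-\in\mathcal I_n$.
\item[(b)] Every $a\in\mathcal I_n$ is within $\gamma_n$ of a polynomial in $T$, and $\norm{T^{q_n}}\le\gamma_n^{q_n}$.
\item[(c)] $\norm{c_{n+1}t_{n+1}^{k_{n+1}-N}-c_nt_n^{k_n-N}(E_n^++E_n^-)}\le\gamma_n$ for $0\le N\le k_n-2$.
\end{enumerate}
Indeed, the members of $\mathcal I_n$ have the form $t_n^2f(t_n)$, where $f$ ranges over a bounded set of polynomials of degree less than $q_n-2$. Together with $\norm{T-t_n}\le2\tau_n$ and $t_n^{q_n}=0$, this gives (b). Write $s=t_{n+1}$ and $y=\varepsilon_n^{-1}s^{q_n}$. By Lemma~\ref{step},
\[
\tfrac12(y^2\pm sy)=t_n^2E_n^\pm+O(\tau_n).
\]
Here and below, the implied constants depend only on $t_n$, $k_n$ and $c_n$. If $a^\pm=t_n^2f^\pm(t_n)$, then
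\[
\tfrac12f^+(s)(y^2+sy)+\tfrac12f^-(s)(y^2-sy)=a^+E_n^++a^-E_n^-+O(\tau_n).
\]
The left-hand side lies in $\Span\{s^k:k\ge2\}$ and has norm at most $1+O(\tau_n)$. Rescaling it gives (a). Finally, (c) follows from the identity $c_{n+1}s^{k_{n+1}-N}=c_ns^{k_n-N-2}y^2$. This proves the claim, and we choose the numbers $\tau_n$ accordingly. By (b), $T$ is quasinilpotent.

We show next that $T$ is transitive. Otherwise there are unit vectors $v$ and $w$ such that $\ip{p(T)v}{w}=0$ for every polynomial $p$. Choose $b\ge1$ and unit vectors $v^0,w^0\in K_{b-1}$ within $1/4$ of $v$ and $w$, respectively. Then $\norm{E_{b-1}^-v^0}=\norm{E_{b-1}^+w^0}=2^{-1/2}$. Fix $n>b$, and let $v'$ and $w'$ be the orthogonal projections of $v$ and $w$ onto $K_n$.

For each string of signs $\sigma=(\sigma_b,\dots,\sigma_{n-1})$, put $E_\sigma=E_b^{\sigma_b}\cdots E_{n-1}^{\sigma_{n-1}}$. On $K_n$ this is the projection onto $K_b\otimes e_\sigma$, where $e_\sigma$ is a tensor product of standard basis vectors. Define $v_\sigma,w_\sigma\in K_b$ by
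\[
E_\sigma v'=2^{-(n-b)/2}\,v_\sigma\otimes e_\sigma,
\qquad
E_\sigma w'=2^{-(n-b)/2}\,w_\sigma\otimes e_\sigma .
\]
The projections $E_\sigma$ are mutually orthogonal. So the average over $\sigma$ of $\norm{v_\sigma-v^0}^2+\norm{w_\sigma-w^0}^2$ is at most $\norm{v'-v^0}^2+\norm{w'-w^0}^2\le1/8$. Therefore, for at least half of the strings, both distances are at most $1/2$. Since $2^{-1/2}-1/2>1/5$, for these strings ($*$) provides $a_\sigma\in\mathcal I_b$ with $\ip{a_\sigma v_\sigma}{w_\sigma}\ge\mu_b$. Put $a_\sigma=0$ for the others. The contraction $G=\sum_\sigma a_\sigma E_\sigma$ then satisfies $\ip{Gv'}{w'}\ge\mu_b/2$.

Grouping the strings by their last sign and using (a), we see by induction on $n$ that every sum $\sum_\sigma a_\sigma E_\sigma$ with $a_\sigma\in\mathcal I_b$ is within $\gamma_b+\dots+\gamma_{n-1}$ of $\mathcal I_n$. By (b), $G$ is within $\gamma_b+\dots+\gamma_n\le\mu_b/4$ of a polynomial in $T$. Thus $\abs{\ip{Gv}{w}}\le\mu_b/4$, and so
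\[
\mu_b/4\le\norm{v-v'}+\norm{w-w'} .
\]
This is false for large $n$. Hence $T$ is transitive.

It remains to find a flat quasiaffinity. Fix $N\ge0$. Since $k_n\to\infty$, condition (c) applies for all large $n$, and it shows that the operators $c_nt_n^{k_n-N}$ are uniformly bounded. If $v\in K_b$, then $(E_n^++E_n^-)v=v$ for $n\ge b$, so (c) also shows that the sequence $(c_nt_n^{k_n-N}v)_n$ is Cauchy. Therefore the strong limit
\[
A_N=\lim_nc_nt_n^{k_n-N}
\]
exists. As $t_n\to T$ in norm, $A_N$ commutes with $T$ and $A_0=A_NT^N$. Take a unit vector $v\in K_0$ with $\norm{c_0t_0^2v}=1$. By (c), $\norm{A_0v}\ge1-\sum_n\gamma_n>0$. So $A_0\ne0$, and $A_0$ is a quasiaffinity by Proposition~\ref{facts}.
\end{proof}

We can now answer the question from the introduction.

\begin{theorem}\label{answer}
There are quasisimilar quasinilpotent operators $T,T'\in\BH$ such that $T$ has no non-trivial invariant subspaces, while $T'$ has an invariant subspace of infinite dimension and infinite codimension.
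\end{theorem}

\begin{proof}
Apply Theorem~\ref{maintheorem} to the operator of Proposition~\ref{tower}.
\end{proof}

\section{Reflexive operators}\label{reflexive}

In this section we allow the spectrum to change. Flatness can then be replaced by a weaker condition, which is also necessary, and we obtain many more invariant subspaces. An operator $R$ is \term{reflexive} if every operator that leaves invariant all the invariant subspaces of $R$ belongs to the weakly closed unital algebra generated by $R$. The left essential spectrum $\sigma_{le}(R)$ consists of those $\lambda$ for which $(R-\lambda)x_n\to0$ for some weakly null sequence of unit vectors $(x_n)$.

We need the following special case of the results of~\cite{BCP} and~\cite{BFLP}.

\begin{theorem}[Brown, Chevreau, Pearcy; Bercovici, Foia\c s, Langsam, Pearcy]\label{bcp}
Let $R$ be a contraction on a separable Hilbert space such that $R^k\to0$ strongly and $\sigma_{le}(R)$ is the closed unit disc. Then $R$ has a non-trivial invariant subspace. Moreover, $R$ is reflexive.
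\end{theorem}

Let $H^2$ be the Hardy space of the unit disc, and let $\mathcal P_m\subseteq H^2$ consist of the polynomials of degree at most $m$. The next lemma takes the place of Lemma~\ref{vectors}. It is a quantitative relative of Kaplansky's theorem that a locally algebraic operator is algebraic.

\begin{lemma}\label{krylov}
Let $A\in\{T\}'$ be a quasiaffinity that divides no non-zero polynomial in $T$. Then for all $m\in\mathbb N$ and $M>0$ there is $w\in\HH$ such that $\norm{Aw}\le1$ and $\norm{p(T)w}^2\ge M\norm p^2$ for all $p\in\mathcal P_m$.
\end{lemma}

\begin{proof}
We first claim that, for every polynomial $p\ne0$ and every subspace $Z$ of finite codimension,
\begin{equation}\label{unbounded}
\sup\{\norm{p(T)w}:w\in Z,\ \norm{Aw}\le1\}=\infty .
\end{equation}
If not, the map $Aw\mapsto p(T)w$, $w\in Z$, extends to an operator $B\in\BH$, and $p(T)-BA$ has finite rank. The image of $\ran p(T)^*$ in the algebraic quotient $\HH/\ran A^*$ is then finite-dimensional. It is invariant under the map induced by $T^*$, so it is annihilated by $q(T)^*$ for some polynomial $q\ne0$. Thus $\ran\,(pq)(T)^*\subseteq\ran A^*$. By Douglas' range inclusion lemma~\cite{D}, $A$ divides $(pq)(T)$, a contradiction.

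For $w\in\HH$ define $L_w:\mathcal P_m\to\HH$ by $L_wp=p(T)w$. We prove the following statement by induction on $r=0,\dots,m+1$. For every pair $\alpha=(Z_\alpha,M_\alpha)$, where $Z_\alpha$ has finite codimension and $M_\alpha>0$, there are $w_\alpha\in Z_\alpha$ and an orthogonal projection $\Pi_\alpha$ of rank $r$ on $\mathcal P_m$ such that
\[
\norm{Aw_\alpha}\le1\qquad\text{and}\qquad L_{w_\alpha}^*L_{w_\alpha}\ge M_\alpha\Pi_\alpha .
\]
The case $r=0$ is trivial, and the case $r=m+1$ gives the lemma.

Assume the statement for some $r\le m$. Direct the pairs $\alpha$ by decreasing $Z_\alpha$ and increasing $M_\alpha$. After passing to a subnet, $\Pi_\alpha$ converges to a projection $\Pi$ of rank $r$. Choose a unit vector $p\in\ker\Pi$, and fix a pair $(Z,M)$. By~\eqref{unbounded}, there is $w'\in Z$ with $\norm{Aw'}\le1$ and $\norm{L_{w'}p}^2\ge5M$. For large $\alpha$, the vector $w_\alpha$ lies in $Z$ and is orthogonal to $T^{*i}T^jw'$ for $0\le i,j\le m$. Then $w=(w'+w_\alpha)/2$ lies in $Z$, we have $\norm{Aw}\le1$, and
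\[
4\norm{L_wf}^2\ge\norm{L_{w'}f}^2+M_\alpha\norm{\Pi_\alpha f}^2
\qquad(f\in\mathcal P_m).
\]
For large $\alpha$, the right-hand side is at least $4M$ on the unit sphere of $\ran\Pi\oplus\mathbb Cp$. Otherwise, unit vectors violating this bound would have a cluster point $f$ with $\Pi f=0$ and $\norm{L_{w'}f}^2\le4M$. This is impossible, since such an $f$ is a unimodular multiple of $p$. By the min-max principle, $L_w^*L_w$ has $r+1$ eigenvalues that are at least $M$. This completes the induction.
\end{proof}

Suppose now that $\norm T<1$. For $w\in\HH$ define $\Gamma_w:\HH\to H^2$ by pairing with the resolvent vectors of $T^*$:
\[
(\Gamma_wx)(z)=\ip{x}{(I-\bar zT^*)^{-1}w}=\sum_{k\ge0}\ip{T^kx}{w}z^k .
\]
Then $\norm{\Gamma_w}\le C\norm w$, where $C=(1-\norm T^2)^{-1/2}$, and $\Gamma_w^*g=g(T^*)w$. The counterpart of~\eqref{Th} is the identity $\Gamma_wT=W\Gamma_w$, where $W$ is the backward shift on $H^2$. If $A\in\{T\}'$, then $\Gamma_wA=\Gamma_{A^*w}$.

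\begin{lemma}\label{approx}
Let $\norm T<1$, and let $A$ be as in Lemma~\ref{krylov}. Then for all $f\in H^2$ and $\delta>0$ there are $w,x\in\HH$ such that
\[
\norm{A^*w}\le\delta,\qquad\norm{Ax}\le\delta,\qquad\norm{\Gamma_wAx-f}\le\delta .
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{facts}, Lemma~\ref{krylov} applies to $T^*$ and $A^*$. So there are vectors $w_n$ such that $\norm{A^*w_n}\le\delta$ and $\norm{p(T^*)w_n}\ge n\norm p$ for all $p\in\mathcal P_n$. Put
\[
g_n=(I+\Gamma_{w_n}\Gamma_{w_n}^*)^{-1}f,\qquad u_n=\Gamma_{w_n}^*g_n=g_n(T^*)w_n .
\]
Then $f-\Gamma_{w_n}u_n=g_n$ and $\norm{g_n}^2+\norm{u_n}^2=\ip{f}{g_n}$. In particular, both sequences are bounded. It is enough to show that $g_n\to0$ weakly. Indeed, $g_n$ and $u_n$ then tend to $0$ in norm, and we may take $w=w_n$ with $n$ large and choose $x$ with $Ax$ close enough to $u_n$.

Suppose that a subsequence of $(g_n)$ converges weakly, hence locally uniformly, to some $g\ne0$. Choose $r$ with $\norm T<r<1$ such that $g$ has no zeros on the circle $\abs z=r$. By Hurwitz's theorem, for large $n$ in the subsequence, $g_n$ has the same number of zeros inside this circle as $g$. Let $b_n$ be the monic polynomial with these zeros. The functions $b_n/g_n$ are analytic near the disc $\abs z\le r$ and uniformly bounded on its boundary. So the operators $(b_n/g_n)(T^*)$ are uniformly bounded. But for large $n$,
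\[
n\le n\norm{b_n}\le\norm{b_n(T^*)w_n}=\norm{(b_n/g_n)(T^*)u_n},
\]
which is a contradiction.
\end{proof}

\begin{theorem}\label{criterion}
Let $T\in\BH$ with $\norm T<1$. The following are equivalent.
\begin{enumerate}
\item[(i)] Some quasiaffinity $A\in\{T\}'$ divides no non-zero polynomial in $T$.
\item[(ii)] $T$ is quasisimilar to a reflexive contraction whose spectrum is the closed unit disc.
\end{enumerate}
If $T$ is transitive, they are also equivalent to the following.
\begin{enumerate}
\item[(iii)] $T$ is quasisimilar to an operator that has a non-trivial invariant subspace.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (i). We use a variant of Rota's model~\cite{Ro}. For $n=1,2,\dots$ in turn, apply Lemma~\ref{approx} with $f(z)=z^n$ and $\delta=\delta_n$ to obtain $w_n$ and $x_n$. Here $\delta_n\le2^{-n}$ is chosen so that $\delta_n\norm{w_j}\le2^{-n}$ and $\delta_n\norm{x_j}\le2^{-n}$ for all $j<n$. Let
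\[
\mathcal K=\HH\oplus H^2\oplus H^2\oplus\cdots,
\qquad
R=T\oplus W\oplus W\oplus\cdots,
\]
and define
\[
Xx=(Ax,\Gamma_{w_1}Ax,\Gamma_{w_2}Ax,\dots).
\]
Since $\norm{\Gamma_{w_n}A}\le C\delta_n$, this is a bounded injective operator from $\HH$ to $\mathcal K$, and $XT=RX$. Let $\HH'$ be the closure of its range and let $T'$ be the restriction of $R$ to $\HH'$. Then $T'$ is a contraction and $T'^k\to0$ strongly.

Let $Y:\HH'\to\HH$ be the projection onto the first coordinate. Then $YT'=TY$, and $Y$ has dense range because $YX=A$. Each $\Gamma_{w_n}$ is continuous, so every vector of $\HH'$ has the form $(u,\Gamma_{w_1}u,\Gamma_{w_2}u,\dots)$. Hence $Y$ is injective, and $T'$ is quasisimilar to $T$.

For $f\in H^2$, let $[f]_n\in\mathcal K$ denote $f$ placed in the $n$-th copy of $H^2$. We have
\[
\norm{\Gamma_{w_j}Ax_n}\le C\norm{w_j}\delta_n\le C2^{-n}\quad(j<n),
\]
\[
\norm{\Gamma_{w_j}Ax_n}\le C\delta_j\norm{x_n}\le C2^{-j}\quad(j>n).
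\]
It follows that $\beta_n:=\norm{Xx_n-[z^n]_n}\to0$. Applying powers of $R$, we get $\dist([z^k]_n,\HH')\le\beta_n$ for $0\le k\le n$. Fix $\lambda$ with $\abs\lambda<1$, and put $f_n=\sum_{k=0}^n\lambda^k[z^k]_n$. These vectors are mutually orthogonal, and their norms are bounded and at least $1$. Also, $\norm{(R-\lambda)f_n}=\abs\lambda^{n+1}$ and $\dist(f_n,\HH')\le\beta_n/(1-\abs\lambda)$. Projecting them onto $\HH'$ and normalizing, we see that $\lambda\in\sigma_{le}(T')$. This set is closed, so it is the closed unit disc. By Theorem~\ref{bcp}, both (ii) and (iii) hold.

Now assume that (i) fails. Let $T'$ be quasisimilar to $T$, with $XT=T'X$ and $YT'=TY$. The quasiaffinity $YX$ commutes with $T$. By Proposition~\ref{facts}, $YXB=p(T)$ for some $B\in\{T\}'$ and some polynomial $p\ne0$. Put $X'=XB$. Then $X'T=T'X'$ and $YX'Y=Yp(T')$, so that
\[
X'Y=p(T').
\]
Let $\lambda\notin\sigma(T)$. The operator $X'(\lambda-T)^{-1}Y$ commutes with $T'$, and its product with $\lambda-T'$ is $p(T')$. Since $\lambda-z$ divides the polynomial $p(\lambda)-p(z)$, it follows that $\lambda-T'$ is invertible unless $p(\lambda)=0$. So $\sigma(T')\setminus\sigma(T)$ is finite, and (ii) fails.

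Suppose in addition that $T$ is transitive. Then $p(T)$ has dense range. Since $p(T')X=Xp(T)$, so does $p(T')$, and hence so does $X'$. Let $\mathcal M$ be a non-zero invariant subspace of $T'$. The closure of $Y\mathcal M$ is a non-zero invariant subspace of $T$, so it is $\HH$. Therefore $X'Y\mathcal M=p(T')\mathcal M$ is dense. It is contained in $\mathcal M$, so $\mathcal M$ is the whole space. Thus (iii) fails.
\end{proof}

Conditions (i) and (iii), as well as reflexivity, are unaffected by multiplication by a non-zero scalar. So the criterion stated in the introduction holds for transitive operators of any norm.

\begin{corollary}\label{refl}
There is a transitive quasinilpotent operator on $\HH$ that is quasisimilar to a reflexive contraction whose spectrum is the closed unit disc.
\end{corollary}

\begin{proof}
Let $T$ be as in Proposition~\ref{tower}, and let $A=A_NT^N$ be flat for $T$. Every non-zero polynomial in $T$ is the product of a power $T^d$ and an invertible operator. If $A$ divided it, we would have $T^d=BA_{d+1}T^{d+1}$ for some $B$. As $T^d$ has dense range, $T$ would be left invertible, which is impossible for a quasinilpotent operator. So condition (i) of Theorem~\ref{criterion} holds.
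\end{proof}

\begin{remark}
By Theorem~\ref{hoover}, none of the non-trivial invariant subspaces obtained in Theorem~\ref{answer} and Corollary~\ref{refl} is hyperinvariant. We do not know whether some transitive operator on $\HH$ fails condition (i) of Theorem~\ref{criterion}, that is, whether some quasisimilarity class consists entirely of transitive operators.
\end{remark}

\end{document}
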